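\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\NN}{\mathbb N}
\newcommand{\En}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Failure of energy conservation for Vlasov--Poisson]{Failure of energy conservation for the Vlasov--Poisson system with density in a critical Lorentz space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smooth solutions of the Vlasov--Poisson system conserve the total energy, and it is a well-known open problem whether distributional solutions do. We show that they need not, for repulsive as well as attractive forces. On the three dimensional torus, every smooth positive function of time is the energy of a nonnegative solution with all velocity moments finite and density in $L^{3/2,q}$, $q>2$. More generally, every smooth distribution function with positive density that obeys the balance of mass and momentum is a strong limit of such solutions. The latter statement is false for $q\le2$.
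\end{abstract}

\maketitle

\section{Introduction}

We study the Vlasov--Poisson system on $\TT^3=\RR^3/\mathbb Z^3$,
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+\dv_v(E_ff)=0,\qquad E_f=\kappa\nabla\Delta^{-1}\rho_f .
\end{equation}
The unknown $f:[0,T]\times\TT^3\times\RR^3\to[0,\infty)$ is the distribution of particles, and $\Delta^{-1}$ inverts the Laplacian after removing the mean. The sign is $\kappa=1$ for a plasma and $\kappa=-1$ for a self-gravitating gas. We write
\[
\rho_f=\int f\,dv,\qquad j_f=\int vf\,dv,\qquad P_f=\int v\otimes v\,f\,dv .
\]
Smooth solutions obey the balance of mass and momentum
\begin{equation}\label{balance}
\partial_t\rho_f+\dv j_f=0,\qquad \partial_tj_f+\dv P_f=\rho_fE_f ,
\end{equation}
and conserve the energy
\[
\En_f(t)=\frac12\iint|v|^2f\,dx\,dv+\frac\kappa2\int|E_f|^2\,dx .
\]
They exist for all times, by \cite{Pf,LP} in the whole space and by \cite{BR} on the torus. For rough data, solutions are obtained by compactness \cite{Ar,DPL,ACF}, a method which gives at best an energy inequality. Ambrosio, Colombo and Figalli \cite[Remark 2.4]{ACF} single out as an open problem whether distributional or renormalized solutions conserve the energy.

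We call \emph{weak solution} a nonnegative $f\in C^0([0,T];L^1(\TT^3\times\RR^3))$ such that $E_ff\in L^1([0,T]\times\TT^3\times\RR^3)$ and \eqref{VP} holds in the sense of distributions. Our main result shows that the energy of a weak solution is arbitrary.

\begin{theorem}\label{thm:energy}
Let $\kappa=\pm1$, $2<q<\infty$ and $\mathfrak e\in C^\infty([0,T];(0,\infty))$. There is a weak solution $f$ of \eqref{VP} such that
\begin{itemize}
\item[(i)] $\En_f(t)=\mathfrak e(t)$ for every $t\in[0,T]$;
\item[(ii)] $e^{|v|}f\in C^0([0,T];L^{101/100}(\TT^3\times\RR^3))$ and $\rho_f\in C^0([0,T];L^{3/2,q}(\TT^3))$;
\item[(iii)] $f(t)$ is a spatially homogeneous Maxwellian for $t=0$, for $t=T$, and whenever $\mathfrak e'(t)=0$.
\end{itemize}
\end{theorem}

A plasma at equilibrium may thus heat up or cool down by any amount and then settle in a different equilibrium.

Earlier work on this question concerns sufficient conditions for conservation. Bardos, Besse and Nguyen \cite{BBN} proved criteria of Onsager type for the relativistic Vlasov--Maxwell system. More recently, Wang \cite{Wang} obtained the energy identity for a class of weak solutions of \eqref{VP}, on $\RR^3$ and on $\TT^3$, through a space-time $L^2$ bound on the density. The failure of uniqueness, which is a different matter, is the subject of \cite{Iac,NU}. We know of no previous counterexample to energy conservation in the repulsive case.

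Our proof is by convex integration, which goes back to Nash \cite{Nash} and was brought to fluid dynamics by De Lellis and Sz\'ekelyhidi \cite{DS09,DS13}. We use concentrated perturbations, as in \cite{BV,MS}. Li \cite{Li} applied the method to the Vlasov--Navier--Stokes system by placing the oscillations in the fluid and solving the kinetic equation exactly. In \eqref{VP} the particles themselves must generate the oscillating force, while $f$ stays nonnegative.

Theorem \ref{thm:energy} is a special case of an $h$-principle. We call \emph{subsolution} a smooth function $f\ge0$ on $[0,T]\times\TT^3\times\RR^3$, rapidly decreasing in $v$ with all its derivatives, such that $\rho_f>0$ and \eqref{balance} holds. We set
\[
\|f\|_{Y_q}=\sup_{t\in[0,T]}\Big(\|e^{|v|}f(t)\|_{L^{101/100}}+\|\rho_f(t)\|_{L^{3/2,q}}\Big).
\]

\begin{theorem}\label{thm:h}
Let $\kappa=\pm1$, $2<q<\infty$ and $\eta>0$. Let $\bar f$ be a subsolution which satisfies \eqref{VP} at all times in $(0,T)\setminus I$, where $I\subset(0,T)$ is open. Then there is a weak solution $f$ which obeys \eqref{balance} in distributions and satisfies
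\[
\|f-\bar f\|_{Y_q}\le\eta,\qquad \En_f\equiv\En_{\bar f},\qquad f(t)=\bar f(t)\ \text{ for }t\in[0,T]\setminus I .
\]
Moreover, $e^{|v|}(f-\bar f)$ and $\rho_f$ are continuous in time with values in $L^{101/100}$ and $L^{3/2,q}$, respectively.
\end{theorem}

One can always take $I=(0,T)$. Both Lorentz exponents in Theorem \ref{thm:h} are optimal.

\begin{proposition}\label{prop:sharp}
Let $\bar f$ be a subsolution. Suppose that weak solutions $f_i$ satisfy $f_i\to\bar f$ in $L^\infty_tL^1_{x,v}$ and $\rho_{f_i}\to\rho_{\bar f}$ in $L^\infty_tL^{3/2,2}_x$. Then $\bar f$ solves \eqref{VP}.
\end{proposition}

\subsection{Strategy of proof}
A subsolution solves \eqref{VP} up to a defect $Q$, which acts as a collision term preserving mass and momentum. We cancel $Q$ by means of actual close encounters between particles.

The building block is a small solution of the Vlasov--Poisson system in $\RR^3$, which we call a \emph{cloud}. Its particles come in from infinity, focus, interact and disperse again, much as a phase-mixed perturbation refocuses in a plasma echo \cite{GOM}. A cloud of amplitude $\eps$, rescaled to have a focus of size $\ell$, has mass $\eps\ell$ and peak density $\eps\ell^{-2}$. During the encounter its velocity distribution changes by about $\eps^2\ell\,w(v)$, for a fixed profile $w$. We switch the cloud on a time $\tau\gg\ell$ before it focuses, and switch it off a time $\tau$ afterwards. If foci are spread over space-time with density $1/\ell$, these cutoffs add up, weakly in $v$, to the source $-\eps^2w$. By Calder\'on's reproducing formula \cite{Cal}, translates and dilates of $\pm w$ suffice to cancel $Q$.

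To get bounds that are uniform in time, we let the clouds focus one after the other; asynchronous blocks are used for the same purpose in \cite{BCK}. The density then has size $\eps$ in $L^{3/2,q}$, whatever $\ell$ is. To make it small we use the bundling of dyadic scales introduced by Bru\'e and Colombo \cite{BC} for the Euler equations. With $N$ families of sizes $2^{-1}\ell,\dots,2^{-N}\ell$, the sources add up, so we need $N\eps^2\sim1$. The Lorentz norm is only
\[
\eps N^{1/q}\sim N^{1/q-1/2},
\]
which is small precisely when $q>2$.

Each cloud conserves energy. However, we cancel $Q$ only in a norm with weight $\jb v^{3/2}$, where $\jb v=(1+|v|^2)^{1/2}$. Its second moment is not removed but moved to larger velocities, and in the limit energy is exchanged with $|v|=\infty$. An inflow of energy from infinite velocity is known for the homogeneous Boltzmann equation \cite{LW}.

\begin{remark}
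Smooth, rapidly decreasing solutions of the Vlasov--Poisson--Boltzmann or Vlasov--Poisson--Landau equation with positive density are subsolutions. They are therefore strong limits of collisionless weak solutions. Also, Lemma \ref{lem:moments} allows one to add $d(t)\Id$ to the tensor $P_f$ of any smooth subsolution, for any small smooth $d$. Hence the energy can be raised or lowered along every smooth, rapidly decreasing solution with positive density.
\end{remark}

\begin{remark}
If $\mathfrak e(0)\ne\mathfrak e(T)$, the end states in Theorem \ref{thm:energy} are not equimeasurable, so $f$ is not transported by a measure preserving flow. We make no claim about renormalized solutions or about the whole space. Proposition \ref{prop:sharp} concerns the approximation in Theorem \ref{thm:h}; we do not determine the least integrability of $\rho_f$ that forces conservation of energy. The exponent $101/100$ has not been optimized.
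\end{remark}

\section{Iteration and Vlasov--Poisson system with a defect}

The \emph{defect} of a smooth function $f$ is
\[
Q_f=\partial_tf+v\cdot\nabla_xf+E_f\cdot\nabla_vf .
\]
The laws \eqref{balance} say that $\int Q_f\,dv=0$ and $\int vQ_f\,dv=0$. For a subsolution, the continuity equation gives $\frac{d}{dt}\frac\kappa2\int|E_f|^2=-\int j_f\cdot E_f$, and so
\begin{equation}\label{energyrate}
\frac{d}{dt}\En_f=\frac12\iint|v|^2Q_f\,dx\,dv .
\end{equation}

Fix $\alpha=1-10^{-3}$. We say that $\zeta:\RR^3\to\RR$ is \emph{admissible} if
\[
|\zeta(v)|\le\jb v^{3/2},\qquad|\zeta(v)-\zeta(v')|\le\jb v^{3/2}|v-v'|^\alpha\quad\text{whenever }|v-v'|\le1 .
\]
We measure defects in the norms
\[
\|Q\|_{\X}=\sup\Big\{\int Q\zeta\,dv:\ \zeta\text{ admissible}\Big\},\qquad
\|Q\|_{L^1\X}=\int_0^T\!\!\int_{\TT^3}\|Q(t,x,\cdot)\|_{\X}\,dx\,dt .
\]
Unless otherwise stated, Lebesgue norms are taken in all the variables.

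\begin{proposition}\label{prop:step}
There is a constant $M$ with the following property. Let $2<q<\infty$ and $\eta>0$. Let $I\subset(0,T)$ be open, and let $f$ be a subsolution with $Q_f=0$ for $t\in(0,T)\setminus I$. Then there is a subsolution $f_1$ such that
\begin{itemize}
\item[(i)] $\|Q_{f_1}\|_{L^1\X}\le\eta$;
\item[(ii)] $\|f_1-f\|_{Y_q}\le\eta$ and $\|E_{f_1}f_1-E_ff\|_{L^1}\le M\|Q_f\|_{L^1\X}+\eta$;
\item[(iii)] $f_1-f$ has compact support in $I\times\TT^3\times\RR^3$, and $\En_{f_1}\equiv\En_f$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:energy} and \ref{thm:h} given Proposition \ref{prop:step}]
Set $f_0=\bar f$, and obtain $f_{i+1}$ from $f_i$ by Proposition \ref{prop:step} with tolerance $2^{-i-1}\eta$. By (iii), the same set $I$ can be used at every step. The sequence $f_i-\bar f$ is Cauchy for $\|\cdot\|_{Y_q}$, and we call $f-\bar f$ its limit. Then $\jb v^2f_i\to\jb v^2f$ in $C^0_tL^1_{x,v}$. Since $L^{3/2,q}\subset L^{6/5}$, we also have $E_{f_i}\to E_f$ in $C_t^0L^2_x$. In particular $f\ge0$ and $\En_f\equiv\En_{\bar f}$.

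By (i) and (ii), $E_{f_i}f_i$ is Cauchy in $L^1$. A subsequence converges almost everywhere to $E_ff$, which identifies the limit. Since $Q_{f_i}\to0$ in distributions, $f$ is a weak solution, and \eqref{balance} passes to the limit as well. This proves Theorem \ref{thm:h}.

For Theorem \ref{thm:energy}, take $I=\{t\in(0,T):\mathfrak e'(t)\neq0\}$ and
\[
\bar f=(2\pi\Theta(t))^{-3/2}e^{-|v|^2/(2\Theta(t))},\qquad \Theta=\tfrac23\,\mathfrak e .
\]
Here $\rho_{\bar f}=1$, $j_{\bar f}=E_{\bar f}=0$ and $P_{\bar f}=\Theta\,\Id$. So $\bar f$ is a subsolution with energy $\mathfrak e$.
\end{proof}

It remains to prove Propositions \ref{prop:sharp} and \ref{prop:step}. The former is proved in Section \ref{sec:prelim}, together with some general tools. Section \ref{sec:blocks} constructs the clouds and places their foci. We define $f_1-f$ in Section \ref{sec:pert} and estimate the new defect in Section \ref{sec:error}.

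\section{Preliminary lemmas}\label{sec:prelim}

\subsection{Lorentz spaces}
For $1<p<\infty$ and $1\le q<\infty$, the space $L^{p,q}(\TT^3)$ carries a norm equivalent to
\begin{equation}\label{lorentz}
\Big(\int_0^\infty\big(\lambda\,|\{|u|>\lambda\}|^{1/p}\big)^q\,\frac{d\lambda}\lambda\Big)^{1/q},
\end{equation}
and it increases with $q$; see \cite{Gra}. The kernel of $\nabla\Delta^{-1}$ belongs to $L^{3/2,\infty}$, so O'Neil's inequalities \cite{ON} give
\[
\|u\,\nabla\Delta^{-1}u'\|_{L^1}\le C\|u\|_{L^{3/2,2}}\|\nabla\Delta^{-1}u'\|_{L^{3,2}}\le C\|u\|_{L^{3/2,2}}\|u'\|_{L^{3/2,2}} .
\]

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Since $f_i\ge0$, at each time
\[
\|E_{f_i}f_i-E_{\bar f}\bar f\|_{L^1}\le C\|\rho_{f_i}\|_{L^{3/2,2}}\|\rho_{f_i}-\rho_{\bar f}\|_{L^{3/2,2}}+\|E_{\bar f}\|_{L^\infty}\|f_i-\bar f\|_{L^1}.
\]
The right-hand side tends to zero uniformly, so \eqref{VP} passes to the limit.
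\end{proof}

\subsection{Anti-divergence and prescribed moments}
For a vector field $u$ on $\TT^3$, set
\[
\mathcal Ru=\nabla\Delta^{-1}u+(\nabla\Delta^{-1}u)^T-(\dv\Delta^{-1}u)\,\Id .
\]
This is a symmetric matrix with $\dv\mathcal Ru=u-\int u$. The kernel of $\mathcal R$ is bounded by $C|x|^{-2}$. Thus $\mathcal R$ is bounded on $L^1$, and by Calder\'on--Zygmund theory it maps $L^{5/4}$ into $W^{1,5/4}$.

\begin{lemma}\label{lem:moments}
Let $f$ be a subsolution. There are smooth functions $p_1,\dots,p_{10}$ of $(t,x,v)$, compactly supported in $v$ and with $|p_i|\le Cf$, such that the following holds. If $m(t,x)=(\rho,j,P)\in\RR^{10}$, with $P$ symmetric, then $h[m]=\sum_im_ip_i$ has moments $(\rho_{h[m]},j_{h[m]},P_{h[m]})=m$.
\end{lemma}

\begin{proof}
Choose $0\le\omega\in C_c^\infty(\RR^3)$ with $\int f\omega\,dv>0$ for all $(t,x)$. The Gram matrix of the ten monomials of degree at most two in $L^2(f\omega\,dv)$ is smooth in $(t,x)$ and positive definite. Let $p_i$ be $f\omega$ times the $i$-th element of the dual basis.
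\end{proof}

\subsection{The norm of the defect}
Clearly $\|Q\|_\X\le\|\jb v^{3/2}Q\|_{L^1}$. We also need two interpolation inequalities.

\begin{lemma}\label{lem:interp}
Let $Q(v)$ and $J(v)$ be supported in $B_R$, and let $0<\delta<1$. Then
\begin{align}
\|Q\|_\X&\le C_R\Big(\delta^\alpha\|Q\|_{L^1}+\delta^{-3}\sup_{\|\zeta\|_{C^3}\le1}\int Q\zeta\,dv\Big),\label{interp1}\\
\|\dv J\|_\X&\le C_R\big(\delta^\alpha\|\dv J\|_{L^1}+\delta^{\alpha-1}\|J\|_{L^1}\big).\label{interp2}
\end{align}
\end{lemma}

\begin{proof}
Cut off an admissible function outside $B_{R+1}$ and mollify it at scale $\delta$. This changes it by at most $C_R\delta^\alpha$ on $B_R$. The result has gradient at most $C_R\delta^{\alpha-1}$ and $C^3$ norm at most $C_R\delta^{-3}$.
\end{proof}

For a function $w$ on $\RR^3$ and $\sigma>0$, we write $w_\sigma=\sigma^{-3}w(\cdot/\sigma)$.

\begin{lemma}\label{lem:decomp}
Let $w\in C_c(\RR^3)$ be radial and not identically zero. There is a constant $C_w$ such that the following holds. Let $f$ and $I$ be as in Proposition \ref{prop:step}, and let $\eta>0$. Then there is a finite sum
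\begin{equation}\label{W}
W(t,x,v)=\sum_{a=1}^As_a\,c_a(t,x)\,w_{\sigma_a}(v-u_a),
\end{equation}
with $s_a=\pm1$, $\sigma_a>0$, $u_a\in\RR^3$ and $0\le c_a\in C_c^\infty(I\times\TT^3)$, such that
\[
\|Q_f-W\|_{L^1\X}\le\eta,\qquad\sum_a\sigma_a\|c_a\|_{L^1}\le C_w\|Q_f\|_{L^1\X}+\eta .
\]
\end{lemma}

\begin{proof}
The function $\hat w$ is smooth, real and radial. Multiplying it by a suitable nonnegative radial cutoff, we find a radial Schwartz function $\vartheta$ with $\hat\vartheta\in C_c^\infty(\RR^3\setminus\{0\})$ and $\int_0^\infty(\hat\vartheta\hat w)(\sigma\xi)\frac{d\sigma}\sigma=1$ for $\xi\ne0$. The function $\hat\Psi(\xi)=\int_1^\infty(\hat\vartheta\hat w)(\sigma\xi)\frac{d\sigma}\sigma$ equals $1$ near the origin and extends to an element of $C_c^\infty(\RR^3)$. Write $Q=Q_f(t,x,\cdot)$. Then
\begin{equation}\label{calderon}
\int_{\sigma'}^{\sigma''}\!\!\int_{\RR^3}\frac{(Q*\vartheta_\sigma)(u)}{\sigma}\,w_\sigma(\cdot-u)\,du\,d\sigma=Q*\Psi_{\sigma'}-Q*\Psi_{\sigma''}.
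\end{equation}
As $\sigma'\to0$, we have $Q*\Psi_{\sigma'}\to Q$ in $L^1(\jb v^{3/2}dv)$. Since $\int Q=0$ and $\int vQ=0$, a second order Taylor expansion of $\Psi$ gives, for $\sigma''\ge1$,
\[
\|\jb v^{3/2}\,Q*\Psi_{\sigma''}\|_{L^1}\le C(\sigma'')^{-1/2}\|\jb v^4Q\|_{L^1}.
\]
Both limits are uniform in $(t,x)$.

Next we claim that
\begin{equation}\label{coeff}
\|Q*\vartheta_\sigma\|_{L^1}\le C\min\{\sigma^{-\alpha},\sigma^{-3/2}\}\,\|Q\|_\X .
\end{equation}
By duality we must bound $\int Q\zeta$ for $\zeta=\omega*\vartheta_\sigma$ with $|\omega|\le1$. If $\sigma\le1$, then $\|\zeta\|_{C^\alpha}\le C\sigma^{-\alpha}$. If $\sigma\ge1$, then $[\nabla\zeta]_{C^{1/2}}\le C\sigma^{-3/2}$, so $\zeta-\zeta(0)-v\cdot\nabla\zeta(0)$ is $C\sigma^{-3/2}$ times an admissible function. Affine functions do not contribute to $\int Q\zeta$, and \eqref{coeff} follows. In particular $\int_0^\infty\|Q*\vartheta_\sigma\|_{L^1}d\sigma\le C_w\|Q\|_\X$.

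Now take $\sigma'$ small and $\sigma''$ large, restrict $u$ to a large ball, and replace the integral in \eqref{calderon} by a Riemann sum. This gives a finite sum with continuous real coefficients that vanish for $t\in(0,T)\setminus I$. Split each coefficient into its positive and negative part. Finally, approximate these parts in $L^1$ by nonnegative functions in $C_c^\infty(I\times\TT^3)$.
\end{proof}

\section{Building blocks}\label{sec:blocks}

The clouds solve the Vlasov--Poisson system in the whole space,
\begin{equation}\label{VPR}
\partial_t\phi+v\cdot\nabla_x\phi+G\cdot\nabla_v\phi=0,\qquad G=\kappa K*\varrho,\qquad\varrho=\int\phi\,dv,
\end{equation}
where $K(x)=x/(4\pi|x|^3)$. From now on $\partial$ stands for any first order derivative in $(t,x)$, and $\gamma=1/200$.

\begin{proposition}[Building blocks]\label{prop:cloud}
There are $\eps_0,C>0$ and a nonzero radial function $w\in C_c(\RR^3)$ with the following property. For $0<\eps\le\eps_0$ there is a smooth solution $\phi\ge0$ of \eqref{VPR}, defined for all $t\in\RR$, such that
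\begin{itemize}
\item[(i)] $\phi$ is supported in $\{|v|\le C,\ |x|\le C\jb t\}$, and
\[
\phi\le C,\qquad|\nabla_v\phi|\le C\jb t^2,\qquad\varrho\le C\eps\jb t^{-3},\qquad|G|\le C\eps(\jb t+|x|)^{-2};
\]
\item[(ii)] for $0\le i\le3$ and $\zeta\in C^i(\RR^3)$,
\[
\Big|\partial^i\!\int\phi\,\zeta\,dv\Big|\le C\|\zeta\|_{C^i}\jb t^{-3-i+\gamma},\qquad|\partial G|\le C\jb t^\gamma(\jb t+|x|)^{-3};
\]
\item[(iii)] there are continuous functions $\psi_\pm$ with $|\int\phi(t,x,v)\,dx-\psi_\pm(v)|\le C\jb t^{-1/2}$ for $\pm t\ge0$;
\item[(iv)] the function $w^\eps=\eps^{-2}(\psi_+-\psi_-)$ is radial and orthogonal to $1,v,|v|^2$, and $w^\eps\to w$ uniformly as $\eps\to0$.
\end{itemize}
\end{proposition}

Property (iv) is the one that cancels the defect: the encounter changes the velocity distribution at second order in the amplitude. Note also that (i) implies
\begin{equation}\label{cost}
\iint\varrho\,|G|\,dx\,dt\le C_0\eps^2,
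\end{equation}
with $C_0$ independent of $\eps$. We prove the proposition in the next three subsections.

\subsection{Decay estimates}
Fix $0\le\varphi\in C_c^\infty(\RR^6)$, invariant under $(x,v)\mapsto(Ox,Ov)$ for all $O\in O(3)$. It will be chosen in Section \ref{sec:datum}. Let $\phi$ solve \eqref{VPR} with $\phi(0)=\eps\varphi$. We use the following consequence of Smulevici's theorem \cite[Theorem 1.1]{Sm}, valid for both signs of $\kappa$; see \cite{BD,HRV} for earlier decay estimates. \emph{If $\eps$ is small, the classical solution is global and}
\begin{equation}\label{smulevici}
|\nabla_x^i\varrho(t,x)|\le C\eps\jb t^{-3-i}\qquad\text{for all }t\in\RR,\ x\in\RR^3,\ 0\le i\le3 .
\end{equation}
The solution is smooth because the datum is, and it is rotation invariant by uniqueness.

We have $\|G\|_\infty\le C\|\varrho\|_{L^1}^{1/3}\|\varrho\|_\infty^{2/3}\le C\eps\jb t^{-2}$. Integrating along characteristics, we find $|v|\le C$ and $|x-tv|\le C\log(2+|t|)$ on the support of $\phi$. Hence $\varrho(t)$ is supported in a ball of radius $C\jb t$, and \eqref{smulevici} gives $|\nabla^iG|\le C\eps\jb t^{-2-i}$ for $i\le3$.

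Set $\Phi(t,y,v)=\phi(t,y+tv,v)$ and $\tilde G(t,y,v)=G(t,y+tv)$. Then
\[
\partial_t\Phi+\tilde G\cdot(\nabla_v-t\nabla_y)\Phi=0,\qquad\|\tilde G(t)\|_{C^3_{y,v}}\le C\eps\jb t^{-2}.
\]
Gronwall's lemma yields $\|\Phi(t)\|_{C^3}\le C\eps\jb t^{C\eps}$. This bounds $\nabla_v\phi=(\nabla_v-t\nabla_y)\Phi$.

Let $m^\zeta=\int\phi\zeta\,dv$. For $|t|\ge1$,
\[
m^\zeta(t,x)=|t|^{-3}\int(\Phi\zeta)\Big(t,y,\frac{x-y}t\Big)\,dy,
\]
where $|y|\le C\log(2+|t|)$. For $\eps_0$ small, this proves the first estimate of (ii) for derivatives in $x$; the case $|t|\le1$ is immediate. Time derivatives follow by induction, on the total order and then on the number of time derivatives, from
\[
\partial_tm^\zeta=-\dv m^{v\zeta}+G\cdot m^{\nabla\zeta},\qquad\partial^iG=\kappa K*\partial^im^1 .
\]
The second identity also gives $|\partial G|\le C\jb t^{-3+\gamma}$. When $|x|$ exceeds twice the radius of the support, we put the derivatives on $K$, using $\partial_t\varrho=-\dv m^v$. We get $|G|\le C\eps|x|^{-2}$ and $|\partial G|\le C|x|^{-3}$ there. This completes (i) and (ii).

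\subsection{Scattering}
The marginal $\psi=\int\phi\,dx$ satisfies
\begin{equation}\label{marginal}
\partial_t\psi=-\dv_v\int\tilde G\,\Phi\,dy,\qquad|\partial_t\psi|\le C\eps^2\jb t^{-2+\gamma}.
\end{equation}
This gives (iii), and $\psi_\pm$ are radial. (Much finer asymptotics are known \cite{CK}.) The solution conserves mass and energy, and $\|G(t)\|_{L^2}\to0$ as $|t|\to\infty$. So $w^\eps$ is orthogonal to $1$ and $|v|^2$, and by symmetry to $v$.

Let $\phi^0(t,x,v)=\varphi(x-tv,v)$ be the free evolution and $G^0$ its field. On bounded time intervals $\|\partial_t\Phi\|_{C^2}\le C\eps^2$. Therefore $\Phi/\eps\to\varphi$ and $\tilde G/\eps\to G^0(t,y+tv)$ in $C^1_{y,v}$ as $\eps\to0$. By \eqref{marginal} and dominated convergence, $w^\eps$ converges uniformly to a radial $w\in C_c(\RR^3)$, and for smooth $\zeta$
\begin{equation}\label{wformula}
\int w\,\zeta\,dv=\iiint\phi^0\,G^0\cdot\nabla\zeta\,dv\,dx\,dt .
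\end{equation}

\subsection{Choice of the datum}\label{sec:datum}
We choose $\varphi$ so that $w\ne0$. Let $\theta,\theta_1,\theta_2$ be nonnegative, nonzero, radial bump functions, supported in $\{|\cdot|<1\}$, $\{1<|\cdot|<2\}$ and $\{4<|\cdot|<5\}$ respectively. Take $\varphi$ such that $\phi^0=\phi^0_1+\phi^0_2$, with
\[
\phi^0_1=\theta(x-(t-5)v)\,\theta_1(v),\qquad\phi_2^0=\theta(x-tv)\,\theta_2(v).
\]
Let $G_1^0,G_2^0$ be the corresponding fields. In \eqref{wformula}, take $\zeta=|v|^2/2$ for $|v|\le2$ and $\zeta=0$ for $|v|\ge4$. Then
\[
\int w\zeta\,dv=\iiint\phi_1^0\;v\cdot(G_1^0+G_2^0)\,dv\,dx\,dt .
\]
The term with $G_1^0$ equals $-\frac\kappa2\int\frac d{dt}\|G_1^0\|_{L^2}^2\,dt=0$.

By spherical symmetry $G_2^0=\kappa\mathcal M(t,|x|)K(x)$, where $\mathcal M(t,r)\ge0$ is the mass of $\phi^0_2$ in $B_r$. It vanishes for $r\le4|t|-1$. On the support of $\phi_1^0$ we have $|x|\le1+2|t-5|$. So $\phi_1^0\mathcal M\neq0$ forces $t<2$, and then $x\cdot v\le|v|-3|v|^2<0$. At $t=0$ we have $|x|\ge4$ on the support of $\phi_1^0$, hence $\mathcal M>0$ there. It follows that $\kappa\int w\zeta<0$. This completes the proof of Proposition \ref{prop:cloud}.

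\subsection{Combinatorial lemma}
We now place the foci. Let $N\in\NN$ and $\nu_1,\dots,\nu_A\in C_c^\infty(I\times\TT^3;[0,1])$. For small $H$ with $1/H\in\NN$, set
\[
\tau=H^{1/4},\qquad\ell=H^5=\tau^{20},\qquad\ell_k=2^{-k}\ell\quad(1\le k\le N).
\]
We partition $\RR\times\TT^3$ into the half-open cubes of side $H$ of the standard grid, and call them \emph{boxes}. Constants implicit in $\lesssim$ and $\simeq$ may depend on $A$ and $N$, but not on $H$.

\begin{lemma}\label{lem:comb}
There are a number $D$ with $D^3\simeq\ell/H$ and finitely many points $y_n=(t_n,x_n)$, each with a label $(a,k)\in\{1,\dots,A\}\times\{1,\dots,N\}$, such that
\begin{itemize}
\item[(a)] each box $\mathcal B$ contains $\lfloor\ell_k^{-1}\int_{\mathcal B}\nu_a\rfloor$ points with label $(a,k)$;
\item[(b)] two points with the same label $(a,k)$ satisfy $|t_n-t_{n'}|\ge\ell_k$;
\item[(c)] the $x_n$ lie on a cubic grid of mesh $D$, and two points with $x_n=x_{n'}$ satisfy $|t_n-t_{n'}|\ge H/2$.
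\end{itemize}
\end{lemma}

\begin{proof}
Number the $H^{-3}$ spatial cubes. Divide each time interval $[iH,(i+1)H)$ into $H^{-3}$ consecutive windows of length $H^4$, and reserve the $j$-th window for the $j$-th cube. A box needs at most $H^4/\ell_k$ points with label $(a,k)$. Give them times in its window, starting from the left endpoint and spaced by $\ell_k$. This gives (b).

A box needs at most $A2^{N+1}/H$ points in total. Set $D=H/\lceil(A2^{N+1}/H)^{1/3}\rceil$, and assign to these points distinct nodes of the grid of mesh $D$ in the spatial cube of the box. Two points at the same node belong to different boxes over the same cube. Their times then differ by at least $H-H^4$.
\end{proof}

Note that $D\simeq\tau^{16/3}$. If $y_n$ has label $(a,k)$, we write $\ell_{(n)}=\ell_k$ and
\[
r_n(t,x)=\ell_{(n)}+|t-t_n|+|x-x_n|,\qquad U_n=\{|t-t_n|<D/2,\ |x-x_n|<D/2\}.
\]
The sets $U_n$ are disjoint by (c). By (b), there are $\lesssim1/\ell$ points in total, and $\lesssim s/\ell$ points with $|t-t_n|\le s$ when $s\ge\ell$. We also define
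\[
\mathcal N(t,x)=\{n:\ |t-t_n|\le\tau,\ (t,x)\notin U_n\},\qquad\Gamma=\sum_n\mathbf 1_{U_n}\,\ell_{(n)}\,r_n^{-2}.
\]

\begin{lemma}\label{lem:sums}
For $H$ small and all $(t,x)$,
\begin{gather}
\sum_{n\in\mathcal N(t,x)}\ell\,r_n^{-3}\lesssim\tau\log(1/\tau),\label{far}\\
\|\Gamma(t)\|_{L^{5/4}}\lesssim D^{6/5},\qquad\int_{\TT^3}\frac{\Gamma(t,x')}{|x-x'|^2}\,dx'\le C,\label{Gamma}
\end{gather}
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
A node $p$ carries at most $C\tau/H$ indices of $\mathcal N(t,x)$, and each of them has $r_n\ge c(D+|x-p|)$. So the sum in \eqref{far} is at most $C(\tau/H)\,\ell D^{-3}\log(1/D)$, as required.

At a given time $\lesssim D/\ell$ of the sets $U_n$ are present. Hence $\int\Gamma^{5/4}dx\lesssim(D/\ell)\,\ell^{5/4}D^{1/2}\le D^{3/2}$. For the last bound, each node carries at most one such set. By rearrangement, each set contributes at most
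\[
\int_{\RR^3}\ell_{(n)}(\ell_{(n)}+|x'|)^{-2}|x'|^{-2}dx'=4\pi .
\]
We use this for the boundedly many nodes with $|x-x_n|\le2D$. Every other node contributes at most $C\ell D|x-x_n|^{-2}$. These terms add up to at most $C\ell D^{-2}$, which tends to zero with $H$.
\end{proof}

\section{Definition of the perturbations}\label{sec:pert}

Let $f$, $I$, $q$, $\eta$ be as in Proposition \ref{prop:step}, and write $\rho=\rho_f$, $E=E_f$. Set $M=C_0C_w$, with $w$ from Proposition \ref{prop:cloud} and $C_0$ from \eqref{cost}. By Lemma \ref{lem:decomp} we fix $W$ as in \eqref{W} with
\begin{equation}\label{choiceW}
\|Q_f-W\|_{L^1\X}\le\frac\eta3,\qquad C_0\sum_a\sigma_a\|c_a\|_{L^1}\le M\|Q_f\|_{L^1\X}+\frac\eta2 .
\end{equation}
For a large integer $N$, put
\begin{equation}\label{params}
\Lambda=1+\max_a\frac{\|c_a\|_\infty}{\sigma_a^3},\qquad\nu_a=\frac{c_a}{\Lambda\sigma_a^3},\qquad\eps=\Big(\frac\Lambda N\Big)^{1/2}.
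\end{equation}
Let $\phi$ be the cloud of amplitude $\eps$, and let $y_n$ be the points of Lemma \ref{lem:comb}. We will first fix $N$ and then let $H\to0$. Accordingly, we adopt these conventions:
\begin{itemize}
\item $C$ may depend on $f$, $q$ and the terms of $W$, but not on $N$ or $H$;
\item constants implicit in $\lesssim$ may also depend on $N$;
\item $o(1)$ tends to zero as $H\to0$ with $N$ fixed;
\item all estimates are meant for $H$ small enough, depending on $N$.
\end{itemize}

By scaling, Galilean invariance and time reversal,
\[
\phi_a(t,x,v)=\sigma_a^{-3}\,\phi\Big(s_at,\frac{x-tu_a}{\sigma_a},s_a\frac{v-u_a}{\sigma_a}\Big)
\]
solves \eqref{VPR}. It satisfies (i)--(iii) of Proposition \ref{prop:cloud}, with new constants and limits $\psi_{a,\pm}$. Since $w^\eps$ is even,
\begin{equation}\label{jump}
\psi_{a,+}-\psi_{a,-}=s_a\,\eps^2\sigma_a^3\,w^\eps_{\sigma_a}(v-u_a).
\end{equation}
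We denote by $W^\eps$ the sum \eqref{W} with $w^\eps$ in place of $w$.

Fix $\chi\in C_c^\infty((-1,1);[0,1])$ with $\chi=1$ on $[-\frac12,\frac12]$. Set $\chi_\tau(s)=\chi(s/\tau)$ and $\chi_n(t)=\chi_\tau(t-t_n)$. Each cloud must fall freely in the field of all the other particles when it focuses. We therefore center it on the curve
\[
z_n(t)=x_n+\frac{(t-t_n)^2}2\Big(E(y_n)+\beta_n\,\chi\Big(\frac{t-t_n}D\Big)\Big),\qquad|\beta_n|\le\tau^{1/2},
\]
where the vectors $\beta_n$ will be chosen in Section \ref{sec:force}. If $y_n$ has label $(a,k)$ and $|t-t_n|\le\tau$, we set
\[
g_n(t,x,v)=\ell_k^{-2}\,\phi_a\Big(\frac{t-t_n}{\ell_k},\frac{x-z_n(t)}{\ell_k},v-\dot z_n(t)\Big).
\]
This function is supported where $|v|\le C$ and $|x-x_n|\le C(\ell_k+|t-t_n|)\le\frac14$, so we may regard it as a function on the torus. The principal perturbation is
\[
g=\sum_n\chi_ng_n\ge0 .
\]
It has compact support in $I\times\TT^3\times\RR^3$.

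Let $\rho_n,j_n$ be the moments of $g_n$. Let $G_n=\kappa K*\rho_n$ be its Euclidean field, considered on the unit cube centered at $x_n$, and let $E_n=\kappa\nabla\Delta^{-1}\rho_n$ be its periodic field. Then
\begin{equation}\label{gn}
\partial_tg_n+v\cdot\nabla_xg_n+(G_n+\ddot z_n)\cdot\nabla_vg_n=0 .
\end{equation}
The difference $E_n-G_n$ is the convolution of $\rho_n$ with a smooth kernel, and $\partial_t\rho_n=-\dv j_n$. We also have $(\tau/\ell_k)^\gamma\lesssim\tau^{-1/10}$. So Proposition \ref{prop:cloud} gives, for $|t-t_n|\le\tau$,
\begin{gather}
\rho_n\le C\eps\,\ell_{(n)}r_n^{-3},\qquad|G_n|\le C\eps\,\ell_{(n)}r_n^{-2},\qquad|E_n-G_n|+|\partial(E_n-G_n)|\le C\ell,\label{size}\\
|\partial(\chi_n\rho_n)|\lesssim\tau^{-1/10}\ell\,r_n^{-4},\qquad|\partial G_n|\lesssim\tau^{-1/10}\ell\,r_n^{-3}.\label{sized}
\end{gather}
Each cloud has mass at most $C\ell$, so
\begin{equation}\label{mass}
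\mu(t):=\int\rho_g(t)\,dx\lesssim\tau,\qquad\Big|\int j_g(t)\,dx\Big|\lesssim\tau .
\end{equation}

\subsection{Equidistribution of the clouds}
The cutoffs produce the source
\[
Q^{(t)}=\sum_n\chi_n'\,g_n .
\]

\begin{lemma}\label{lem:equi}
For every $\zeta\in C^3(\RR^3)$ we have $\big\|\int(Q^{(t)}+W^\eps)\,\zeta\,dv\big\|_{C^2_{t,x}}\lesssim\tau^{3/4}\|\zeta\|_{C^3}$.
\end{lemma}

\begin{proof}
Assume $\|\zeta\|_{C^3}\le1$. Fix a label $(a,k)$ and write $\lambda=\ell_k$. For $y=(t',x')$ and $s=t-t'$, define
\[
\mathcal K(t,x;y)=\lambda^{-3}\chi_\tau'(s)\int\phi_a\Big(\frac s\lambda,\frac{x-x'-\frac12s^2E(y)}\lambda,v\Big)\,\zeta(v+sE(y))\,dv .
\]
On the support of $\chi_n'$ we have $|t-t_n|\ge\tau/2>D$, so $\beta_n$ plays no role there. The contribution of this label to $\int Q^{(t)}\zeta\,dv$ is thus $\lambda\sum_n\mathcal K(t,x;y_n)$.

The kernel $\mathcal K$ vanishes unless $|y-(t,x)|\le C\tau$. By Proposition \ref{prop:cloud}(ii), its derivatives of order $i\le3$ in $(t,x,y)$ are $\lesssim\tau^{-4-i-1/10}$. By Lemma \ref{lem:comb}(a), $\lambda$ times the number of points in a box $\mathcal B$ differs from $\int_{\mathcal B}\nu_a\le H^4$ by at most $\lambda\le H^5$. Hence, for $i\le2$,
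\[
\Big|\lambda\sum_{y_n\in\mathcal B}\partial^i\mathcal K(t,x;y_n)-\int_{\mathcal B}\nu_a(y)\,\partial^i\mathcal K(t,x;y)\,dy\Big|\lesssim H^5\tau^{-7-1/10}.
\]
At most $C(\tau/H)^4$ boxes contribute. So we may replace the sum by $\int\nu_a\mathcal K\,dy$, at a cost $\lesssim H\tau^{-3-1/10}=\tau^{9/10}$ in $C^2_{t,x}$.

For $|s|\le\tau$, the map $x'\mapsto z=x'+\frac12s^2E(t-s,x')$ is a diffeomorphism close to the identity. Substituting $z=x-\lambda\xi$, we obtain
\[
\int\nu_a\mathcal K\,dy=\int\chi_\tau'(s)\iint\phi_a\Big(\frac s\lambda,\xi,v\Big)\,\Xi(t,s,x-\lambda\xi,v)\,dv\,d\xi\,ds,
\]
where
\[
\Xi(t,s,z,v)=\nu_a(t-s,x')\,\det(\nabla_zx')\,\zeta\big(v+sE(t-s,x')\big).
\]
The function $\Xi$ is bounded in $C^3$, and $\Xi(t,0,x,v)=\nu_a(t,x)\zeta(v)$. On the domain of integration $|s|+\lambda|\xi|\le C\tau$. We may therefore replace $\Xi$ by $\nu_a(t,x)\zeta(v)$, at a cost $\lesssim\tau$ in $C^2_{t,x}$.

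The integral of $\chi_\tau'$ over $\{\pm s>0\}$ is $\mp1$. By Proposition \ref{prop:cloud}(iii), what remains is
\[
-\nu_a(t,x)\Big(\int(\psi_{a,+}-\psi_{a,-})\,\zeta\,dv+O\big((\ell/\tau)^{1/2}\big)\Big).
\]
We conclude by summing over $k$ and $a$, using \eqref{jump} and $N\eps^2\sigma_a^3\nu_a=c_a$.
\end{proof}

The function $W^\eps$ is orthogonal to $1,v,|v|^2$, and all velocities involved are bounded. Setting $S_0=\int Q^{(t)}dv$ and $S_1=\int vQ^{(t)}dv$, we deduce
\begin{equation}\label{S}
\|S_0\|_{C^2}+\|S_1\|_{C^2}+\Big\|\int|v|^2Q^{(t)}dv\Big\|_{C^0}\lesssim\tau^{3/4}.
\end{equation}

\subsection{The force on a cloud}\label{sec:force}
The field generated by $g$ is $E_g=\sum_n\chi_nE_n$. We set
\[
F_n=E+E_g-G_n-\ddot z_n,\qquad\mathcal F=\sum_n\chi_n\rho_n|F_n| .
\]
Thus $F_n$ is the part of the total force that is missing from \eqref{gn}.

\begin{lemma}\label{lem:force}
The vectors $\beta_n$ can be chosen so that $|F_n|\lesssim\ell^{-1}$ on the support of $\chi_n\rho_n$, and
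\begin{gather}
|E_g|+\mathcal F\le C(\eps\Gamma+\tau^{1/2}),\label{forcepoint}\\
\|\partial_tE_g\|_{L^1}+\Big\|\partial_t\sum_n\chi_n\rho_nF_n\Big\|_{L^1}=o(1).\label{forcetime}
\end{gather}
\end{lemma}

\begin{proof}
We have $\partial_tE_g=\sum_n\chi_n\partial_tE_n+\kappa\nabla\Delta^{-1}S_0$. So \eqref{far}, \eqref{size}, \eqref{sized} and \eqref{S} give, for any choice of the $\beta_n$,
\begin{equation}\label{others}
\begin{aligned}
|E_g-G_n|+|\partial(E_g-G_n)|&\lesssim\tau^{3/4}&&\text{in }U_n,\\
|E_g|+|\partial E_g|&\lesssim\tau^{3/4}&&\text{outside }\textstyle\bigcup_nU_n,\\
\textstyle\sum_{n\in\mathcal N(t,x)}\chi_n\rho_n&\lesssim\tau^{3/4}&&\text{everywhere}.
\end{aligned}
\end{equation}
This proves the bound on $E_g$ in \eqref{forcepoint}. It also shows that the continuous map $(\beta_n)_n\mapsto\big((E_g-G_n)(y_n)\big)_n$ sends the product of the closed balls of radius $\tau^{1/2}$ into itself. By Brouwer's theorem it has a fixed point, which is our choice.

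In $U_n$ we have $\ddot z_n=E(y_n)+\beta_n$. Hence $F_n(y_n)=0$, and by \eqref{others}
\begin{equation}\label{Fnear}
|\partial F_n|\le C,\qquad|F_n|\le Cr_n\qquad\text{in }U_n .
\end{equation}
On the rest of the support of $\chi_n\rho_n$ we have $D/2\le r_n\le C\tau$ and $|\ddot z_n-E(y_n)|\le C\tau^{1/2}$. By \eqref{size} and \eqref{sized}, $|G_n|+|\partial G_n|\le\tau$ there. Therefore
\begin{equation}\label{Ffar}
|F_n|\le C(\eps\Gamma+\tau^{1/2}),\qquad|\partial_tF_n|\le C+|\partial_tE_g|+C\tau^{1/2}D^{-1}\mathbf 1_{\{|t-t_n|\le D\}} .
\end{equation}
Since $\Gamma\lesssim\ell^{-1}$, the first claim follows. The bound on $\mathcal F$ follows from \eqref{size}, \eqref{Fnear}, \eqref{Ffar} and the last line of \eqref{others}.

We turn to \eqref{forcetime}. Recall that there are $\lesssim1/\ell$ clouds, so $\sum_n\int_{U_n}\ell r_n^{-3}\,dx\,dt\lesssim D$. By \eqref{sized} and \eqref{others},
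\[
\|\partial_tE_g\|_{L^1}\lesssim\tau^{3/4}+\tau^{-1/10}D .
\]
In $U_n$ we have $|\partial_t(\chi_n\rho_nF_n)|\lesssim\tau^{-1/10}\ell r_n^{-3}$, so these sets contribute $\lesssim\tau^{-1/10}D$ in total.

Outside $U_n$ we use \eqref{Ffar}. Note that $\sum_n\int\ell r_n^{-4}\,dx\,dt\lesssim\log(1/\ell)$, and that $\sum_{n\in\mathcal N(t,x)}\ell r_n^{-4}\lesssim D^{-1}$ by \eqref{far}. Together with \eqref{Gamma}, this gives
\[
\sum_n\int_{U_n^c}|\partial_t(\chi_n\rho_n)|\,|F_n|\lesssim\tau^{-1/10}\big(D^{-1}D^{6/5}+\tau^{1/2}\log(1/\ell)\big)=o(1).
\]
Finally, each cloud has mass at most $C\ell$, so
\[
\sum_n\int_{U_n^c}\chi_n\rho_n|\partial_tF_n|\lesssim\tau^{3/4}\big(1+\|\partial_tE_g\|_{L^1}\big)+\tau^{1/2}=o(1).\qedhere
\]
\end{proof}

\subsection{Correction of the balance laws}
The function $f+g$ does not satisfy \eqref{balance}, and we correct it using Lemma \ref{lem:moments}. Set
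\[
b=\rho E_g-\mu\,(E+E_g)+\sum_n\chi_n\rho_nF_n ,
\]
and define $h=h[m]$, where $m=(\rho_h,j_h,P_h)$ is given by
\[
\rho_h=-\mu,\qquad j_h=-\nabla\Delta^{-1}S_0-\int j_g\,dx,\qquad P_h=\mathcal R(b-S_1)+(\Delta^{-1}\partial_tS_0)\,\Id .
\]
We put
\[
\tilde f=f+g+h .
\]
Its density is $\tilde\rho=\rho+\rho_g-\mu$ and its field is $\tilde E=E+E_g$. The corrector $h$ vanishes at all times at which every $\chi_n$ vanishes in a neighborhood. So it has compact support in $I\times\TT^3\times\RR^3$.

Let us check \eqref{balance} for $\tilde f$. By \eqref{gn} and the definition of $b$,
\[
\partial_t\rho_g+\dv j_g=S_0,\qquad\partial_tj_g+\dv P_g=S_1-b+\tilde\rho\tilde E-\rho E .
\]
A periodic density exerts no net force on itself, so $\int\tilde\rho\tilde E=\int\rho E=0$. Integrating in $x$, we get
\begin{equation}\label{means}
\dot\mu=\int S_0\,dx,\qquad\frac d{dt}\int j_g\,dx=\int(S_1-b)\,dx .
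\end{equation}
It follows that
\[
\partial_t\rho_h+\dv j_h=-S_0,\qquad\partial_tj_h+\dv P_h=b-S_1 .
\]
Adding these identities to those for $g$ and $f$ proves \eqref{balance}.

By Lemma \ref{lem:force}, \eqref{mass}, \eqref{S} and \eqref{means}, we have $|b|\le C(\eps\Gamma+\tau^{1/2})$ and $\|\partial_tb\|_{L^1}=o(1)$. We combine this with \eqref{Gamma}, \eqref{S}, \eqref{means} and the mapping properties of $\mathcal R$. The result is
\begin{equation}\label{mbounds}
\|m\|_{L^\infty}\le C\eps+o(1),\qquad\|m\|_{L^\infty_tL^{5/4}_x}+\|\partial m\|_{L^1}=o(1).
\end{equation}
Since $|h|\le C|m|f$, we obtain $\tilde f\ge f/2$ once $N$ is large and $H$ is small. Thus $\tilde f$ is a subsolution.

\subsection{Estimate on $\|\tilde f-f\|_{Y_q}$}
At each time $\|g\|_{L^1}\lesssim\tau$. Moreover $\|g\|_{L^\infty}\lesssim\ell^{-3}$, since $g_n\lesssim\ell^{-2}$. The velocity supports of $g$ and $h$ are bounded independently of $H$, and $\tau\ell^{-3/100}=\tau^{2/5}$. With \eqref{mbounds}, this gives
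\begin{equation}\label{Lr}
\sup_t\|e^{|v|}(g+h)\|_{L^{101/100}}=o(1).
\end{equation}

We now estimate the density at a fixed time $t$. Let $\rho_*=\max_n\chi_n\rho_n$. By \eqref{others} and \eqref{mass}, $|\tilde\rho-\rho|\le\rho_*+o(1)$. Fix a label $(a,k)$ and an integer $i\ge1$. By Lemma \ref{lem:comb}(b), at most two clouds with this label satisfy $(i-1)\ell_k\le|t-t_n|<i\ell_k$. Each of them has density at most $C\eps\ell_k^{-2}i^{-3}$, on a set of measure at most $C\ell_k^3i^3$. It can exceed a level $\lambda$ only if $i\le i_k:=(C\eps/(\lambda\ell_k^2))^{1/3}$. Hence
\[
|\{\rho_*>\lambda\}|\le C\sum_{k:\,i_k\ge1}\ell_k^3\,i_k^4\le C\Big(\frac\eps\lambda\Big)^{4/3}\sum_{k:\,\ell_k^2\le C\eps/\lambda}\ell_k^{1/3}.
\]
The last sum is geometric. It is at most $C\min\{\ell,(\eps/\lambda)^{1/2}\}^{1/3}$, and it is empty for $\lambda>C\eps4^N\ell^{-2}$. Therefore
\[
\lambda\,|\{\rho_*>\lambda\}|^{2/3}\le C\eps\,\min\Big\{1,\Big(\frac{\lambda\ell^2}\eps\Big)^{1/9}\Big\}\,\mathbf 1_{\{\lambda\le C\eps4^N\ell^{-2}\}} .
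\]
Inserting this in \eqref{lorentz} and recalling \eqref{params}, we find
\begin{equation}\label{Lq}
\sup_t\|\tilde\rho-\rho\|_{L^{3/2,q}}\le C\eps N^{1/q}+o(1)\le CN^{1/q-1/2}+o(1).
\end{equation}

\subsection{Estimate on $\|\tilde E\tilde f-Ef\|_{L^1}$}
We decompose
\[
\tilde E\tilde f-Ef=E_gf+\tilde Eh+\sum_n\chi_n(F_n+\ddot z_n)g_n+\sum_n\chi_nG_ng_n .
\]
By \eqref{forcepoint} and \eqref{Gamma},
\begin{equation}\label{L1force}
\|E_g\|_{L^1}+\|\mathcal F\|_{L^1}\lesssim\tau^{1/2}.
\end{equation}
With \eqref{mass} and \eqref{mbounds}, this shows that the first three terms are $o(1)$ in $L^1$. By \eqref{cost} and scaling, a cloud with label $(a,k)$ satisfies $\iint\chi_n\rho_n|G_n|\,dx\,dt\le C_0\eps^2\sigma_a^4\ell_k$. There are at most $\ell_k^{-1}\|\nu_a\|_{L^1}$ such clouds. Using \eqref{params} and \eqref{choiceW}, we conclude that
\begin{equation}\label{nonlin}
\|\tilde E\tilde f-Ef\|_{L^1}\le C_0N\eps^2\sum_a\sigma_a^4\|\nu_a\|_{L^1}+o(1)\le M\|Q_f\|_{L^1\X}+\frac\eta2+o(1).
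\end{equation}

\section{New error}\label{sec:error}

By \eqref{gn},
\begin{equation}\label{newdefect}
Q_{\tilde f}=Q_f+Q^{(l)}+Q^{(t)}+Q^{(q)},
\end{equation}
where $Q^{(t)}=\sum_n\chi_n'g_n$ as above, and
\[
Q^{(l)}=E_g\cdot\nabla_vf+(\partial_t+v\cdot\nabla_x+\tilde E\cdot\nabla_v)h,\qquad Q^{(q)}=\dv_v\sum_n\chi_nF_ng_n .
\]

\subsection{Linear error}
The functions $p_i$ of Lemma \ref{lem:moments} are smooth and depend only on $f$. So \eqref{mbounds} and \eqref{L1force} give
\begin{equation}\label{linear}
\|\jb v^2Q^{(l)}\|_{L^1}\le C\big(1+\|m\|_{L^\infty}\big)\|E_g\|_{L^1}+C\|m\|_{W^{1,1}}=o(1).
\end{equation}

\subsection{Temporal error}
This is the term that cancels $Q_f$. There are $\lesssim1/\ell$ clouds, each of mass at most $C\ell$, so $\|Q^{(t)}+W^\eps\|_{L^1}\lesssim1$. Lemma \ref{lem:equi} and \eqref{interp1} with $\delta=\tau^{1/8}$ yield
\[
\|Q^{(t)}+W^\eps\|_{L^1\X}\lesssim\tau^{\alpha/8}+\tau^{3/8}.
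\]
By \eqref{choiceW},
\begin{equation}\label{temporal}
\|Q_f+Q^{(t)}\|_{L^1\X}\le\frac\eta3+\|W-W^\eps\|_{L^1\X}+o(1).
\end{equation}

\subsection{Quadratic error}
Write $Q^{(q)}=\dv_vJ$ with $J=\sum_n\chi_nF_ng_n$. By \eqref{L1force}, $\|J\|_{L^1}\lesssim\tau^{1/2}$. For the divergence a crude bound is enough. Proposition \ref{prop:cloud}(i) gives $|\nabla_vg_n|\lesssim\ell^{-4}$, and $|F_n|\lesssim\ell^{-1}$, so $\|\dv_vJ\|_{L^1}\lesssim\ell^{-6}$. We apply \eqref{interp2} with $\delta=\ell^7=\tau^{140}$ and obtain
\begin{equation}\label{quadratic}
\|Q^{(q)}\|_{L^1\X}\lesssim\ell^{7\alpha-6}+\tau^{1/2-14/100}=o(1).
\end{equation}
An integration by parts in $v$ also gives $\|\int|v|^2Q^{(q)}dv\|_{L^1}\le C\|J\|_{L^1}=o(1)$.

\subsection{Energy correction and proof of Proposition \ref{prop:step}}
Let $d(t)=\En_{\tilde f}(t)-\En_f(t)$, which is smooth and compactly supported in $I$. By \eqref{energyrate} and \eqref{newdefect},
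\[
\dot d=\frac12\iint|v|^2\big(Q^{(l)}+Q^{(t)}+Q^{(q)}\big)\,dx\,dv .
\]
From \eqref{linear}, \eqref{S} and the bound following \eqref{quadratic}, we get $\|d\|_{L^\infty}\le\|\dot d\|_{L^1}=o(1)$. We finally define
\[
f_1=\tilde f+h',\qquad h'=h\big[(0,0,-\tfrac23\,d(t)\,\Id)\big].
\]
The corrector $h'$ leaves the density, the current and the field unchanged, and it adds to $P$ a tensor that is constant in $x$. So \eqref{balance} still holds. The energy changes by $-d$, hence $\En_{f_1}\equiv\En_f$. Moreover $|h'|\le o(1)f$, so $f_1\ge f/4$ is a subsolution. This proves (iii).

As in \eqref{linear}, the change of the defect satisfies
\[
\|\jb v^2(\partial_t+v\cdot\nabla_x+\tilde E\cdot\nabla_v)h'\|_{L^1}=o(1).
\]
We also have $\|h'\|_{Y_q}+\|\tilde Eh'\|_{L^1}=o(1)$.

It remains to fix the parameters. Since $q>2$ and $w^\eps\to w$ uniformly with bounded supports, we can take $N$ so large that
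\begin{itemize}
\item $\eps\le\eps_0$, and $\eps$ is small enough for the positivity of $\tilde f$;
\item the term $CN^{1/q-1/2}$ in \eqref{Lq} is at most $\eta/2$;
\item $\|W-W^\eps\|_{L^1\X}\le\eta/3$.
\end{itemize}
We then take $H$ small. Property (i) follows from \eqref{linear}, \eqref{temporal} and \eqref{quadratic}. Property (ii) follows from \eqref{Lr}, \eqref{Lq} and \eqref{nonlin}. \qed

\end{document}
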